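\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\setlist{noitemsep}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thrm}{Theorem}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}[lemm]{Proposition}
\theoremstyle{definition}
\newtheorem{deef}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\me}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\ank}[1]{\langle #1\rangle}
\newcommand{\nrm}[1]{\lVert #1\rVert}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\db}{\bar\partial}
\newcommand{\Kac}{\mathrm{Kac}}
\renewcommand{\Re}{\operatorname{Re}}

\title{The Stress Tensor and the Infrared Central Charge of $P(\phi)_2$,\\
with application to Conformal Invariance of Critical $\phi^4_2$}
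\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the $\phi^4_2$ quantum field theory at its critical point is conformally invariant at large distances. Every subsequential scaling limit is non-Gaussian and M\"obius covariant, and satisfies the Virasoro Ward identities with central charge $1-6/(k(k+1))$ for one integer $k\ge3$. The critical exponent $\eta$ exists, is positive, and is four times a weight in the Kac table. We do not prove the expected value $k=3$. The result rests on two theorems valid for every $P(\phi)_2$ model at every coupling. In each pure vacuum state, the rescaled stress tensor converges to a Virasoro field whose central charge is in the discrete series and is given by Cardy's sum rule. Moreover, the truncated two point function decays at least like a power. The main ingredient is an energy bound for the stress tensor, sharp at all scales, which we obtain by moving a point splitting onto a light ray.
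\end{abstract}

\tableofcontents

\section{Introduction}

Segal \cite{Segal} wrote his axioms for conformal field theories. Pickrell \cite{Pickrell} and Lin \cite{Lin} showed that the $P(\phi)_2$ model obeys their Riemannian version, and Lin deduced that the model has a \textbf{mass gap} on periodic surfaces which are infinite in one direction. As is stressed in \cite{Lin}, the model has no conformal symmetry.

On the plane the gap can close, and conformal symmetry is then expected to appear at large distances. The physical argument is well known. The central charge is $1$ at short distances and decreases along the renormalization group \cite{Zam1}. Where it stops decreasing the theory is conformal \cite{Polchinski}. Unitarity leaves only a discrete set of values below $1$ \cite{FQS}. Hence the critical $P(\phi)_2$ theories should be described by the \textbf{minimal models} of Belavin, Polyakov and Zamolodchikov \cite{BPZ,Zam2}. This argument presupposes that the stress tensor and the field have nontrivial large distance limits, in a strongly coupled model which has no known exact solution. The purpose of this article is to construct these limits and prove their conformal invariance. We first introduce the objects in the case where they can be computed.

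\subsection{Example of the Massive Free Field and its Stress Tensor}

Let $\phi$ be the Gaussian field on $\mb{R}^2=\mb{C}$ with covariance $C(z)=K_0(m|z|)/2\pi$, and put
\begin{equation}\label{eqn-T-formal}
J=\partial\phi,\qquad T=-2\pi\,\wick{J^2}.
\end{equation}
The field $T$ is the spin two component of the \textsf{stress tensor}. By Wick's theorem,
\[
\ank{T(0)T(z)}=\frac{c(|z|)}{2z^4},\qquad c(r)=\tfrac14(mr)^4K_2(mr)^2 .
\]
The function $c(r)$ decreases from $1$ to $0$. The power $z^{-4}$ is dictated by the spin, so $T$ can be rescaled without knowing any critical exponent. We shall see that this remains true with interaction, and that the limit $c(\infty)$ is quantized.

\subsection{Main Results}

Let $P$ be a real polynomial of even degree $d\ge4$ with positive leading coefficient. A \textsf{vacuum state} is a Euclidean invariant, reflection positive, infinite volume $P(\phi)_2$ measure satisfying the usual bounds (definition \ref{def-vacuum}). It is \textsf{pure} if its vacuum vector is unique. Pure vacuum states exist for every $P$ \cite{FS}. We give a meaning to (\ref{eqn-T-formal}) in all vacuum states in section \ref{sec-T}. Write
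\[
G(|z|)=\ank{\phi(0)\phi(z)}-\ank{\phi}^2,\qquad
\phi_\lambda(z)=\frac{\phi(\lambda z)-\ank{\phi}}{G(\lambda)^{1/2}},\qquad T_\lambda(z)=\lambda^2T(\lambda z),
\]
and, for integers $k\ge2$,
\[
c_k=1-\frac{6}{k(k+1)},\qquad
\Kac_k=\Big\{\frac{((k+1)r-ks)^2-1}{4k(k+1)}\ :\ 1\le r\le k-1,\ 1\le s\le k\Big\}.
\]
The first theorem below is deduced from the other two.

\begin{thrm}[conformal invariance of critical $\phi^4_2$]\label{thrm-phi4}
Fix $g>0$. Let $\mu_\sigma$ be the infinite volume half-Dirichlet state for $P=g\phi^4+\sigma\phi^2$, and let $\sigma_c=\inf\{\sigma:\int G_\sigma(|z|)\,\dd^2z<\infty\}$ be the critical point. There are an integer $k\ge3$ and a weight $h\in\Kac_k$, with $0<h\le\frac12$, such that the following holds for $\mu_{\sigma_c}$.
\begin{enumerate}[(i)]
\item For all $r>0$, $G(\lambda r)/G(\lambda)\to r^{-4h}$ as $\lambda\to\infty$. In particular $G(r)=r^{-4h+o(1)}$.
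\item Every sequence $\lambda\to\infty$ has a subsequence along which all joint correlation functions of $\phi_\lambda$ and $T_\lambda$ converge, locally uniformly at distinct points.
\item In every such limit, for $X=\prod_iT(z_i)\prod_j\phi(w_j)$,
\begin{equation}\label{eqn-BPZ}
\ank{T(z)X}=\sum_i\frac{c_k\ank{X_i}}{2(z-z_i)^4}
+\Big[\sum_i\Big(\frac{2}{(z-z_i)^2}+\frac{\partial_{z_i}}{z-z_i}\Big)
+\sum_j\Big(\frac{h}{(z-w_j)^2}+\frac{\partial_{w_j}}{z-w_j}\Big)\Big]\ank{X},
\end{equation}
where $X_i$ is $X$ without the factor $T(z_i)$. For every M\"obius map $f$ with no pole at the $w_j$,
\begin{equation}\label{eqn-mobius}
\ank{\phi(w_1)\cdots\phi(w_n)}=\prod_j|f'(w_j)|^{2h}\,\ank{\phi(f(w_1))\cdots\phi(f(w_n))}.
\end{equation}
The limit is reflection positive and is not Gaussian.
\end{enumerate}
\end{thrm}

\begin{thrm}[power law decay]\label{thrm-decay}
For every vacuum state of every $P$ there are $\kappa>0$ and $K<\infty$ such that
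\[
0\le G(r)-G(\infty)\le Kr^{-\kappa},\qquad r\ge1 .
\]
The constants are uniform over bounded families of vacuum states (definition \ref{def-vacuum}). In a pure state $G(\infty)=0$.
\end{thrm}

\begin{thrm}[quantization of the infrared central charge]\label{thrm-vir}
In every pure vacuum state of every $P$, the correlation functions of $T_\lambda$ converge as $\lambda\to\infty$, locally uniformly at distinct points, to the vacuum correlation functions of the Virasoro algebra with central charge $c_k$, for some integer $k\ge2$. With $U=P+\frac12m^2\phi^2$ and $\Theta=\wick{U(\phi)}+\frac1{8\pi}\wick{U''(\phi)}$, one has
\begin{equation}\label{eqn-sum-rule}
12\pi\int|z|^2\big(\ank{\Theta(0)\Theta(z)}-\ank{\Theta}^2\big)\,\dd^2z=1-c_k=\frac{6}{k(k+1)}.
\end{equation}
\end{thrm}

\begin{rem}
Universality predicts $k=3$ and $h=1/16$ in theorem \ref{thrm-phi4}, the values of the Ising model. We do not prove this. Nor do we prove that the higher correlation functions of $\phi$ are independent of the subsequence, although $k$ and $h$ are. Domains with boundary are not considered.
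\end{rem}

\subsection{Main Novelties, Comments, Organisation}

The proofs contain \textbf{three new steps}. The first is the bound $\nrm{\me^{-rH}T\me^{-rH}}\le Kr^{-2}$ for \emph{all} $r>0$, with a universal constant. We define $T$ by averaging $J(\zeta)J(0)$ over a small circle. Making the angle complex moves this circle close to a light ray, where the canonical bound on $J$ suffices to estimate the product.

The second is the exclusion of the degenerate case $h=0$. If $J$ decayed almost like a field of dimension one, then a massless current would survive in some low energy sector, and would force central charge at least $1$ there. We show that all such sectors have lost a definite amount of central charge at unit distance. Working with operator norms makes this argument uniform as one approaches a critical point.

The third is a quantitative Reeh--Schlieder argument. It combines operator bounds on $T$ with mere moment bounds on $\phi$ to control all mixed correlation functions.

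\paragraph{Earlier work.} Conformal invariance is known for the exactly solvable planar Ising model, see Chelkak, Hongler and Izyurov \cite{CHI}. For small perturbations of that model, the scaling limit of the energy correlations was found by Giuliani, Greenblatt and Mastropietro \cite{GGM}. For $\phi^4_2$, the existence of the critical point goes back to Glimm and Jaffe \cite{GJ74}, Glimm, Jaffe and Spencer \cite{GJS}, and McBryan and Rosen \cite{MR}. We know of no earlier proof of conformal invariance, or of the existence of $\eta$, for this model.

Several ideas are borrowed. The sum rule (\ref{eqn-sum-rule}) was predicted by Cardy \cite{Cardy}, and the spectral form of the $c$-theorem is due to Cappelli, Friedan and Latorre \cite{CFL}. The bound on $J$ is a form of the gradient bounds of Glimm and Jaffe \cite{GJ72} and Herbst \cite{Herbst}. Projecting onto the kernel of a lightlike translation is Buchholz's description of massless waves \cite{Buchholz}. The derivation of the Virasoro relations from scale invariance is the argument of L\"uscher and Mack \cite{LM}, and lemma \ref{lemm-sugawara} is a form of the Sugawara construction. The flow of $\phi^4_2$ has been studied numerically on the light cone in \cite{AGKKW}.

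\paragraph{Organisation.} Section \ref{sec-states} collects properties of vacuum states. Section \ref{sec-T} constructs $T$ and proves its Ward identities. Sections \ref{sec-ray}, \ref{sec-vir} and \ref{sec-field} prove theorems \ref{thrm-decay}, \ref{thrm-vir} and \ref{thrm-phi4} respectively. The appendix states the results we quote on the Virasoro algebra and on $\phi^4_2$, and recalls ultraproducts.

\subsection{Notations}

$z=t+\ii x$, where $t$ is Euclidean time; $\partial=\frac12(\partial_t-\ii\partial_x)$; $\Delta=-4\partial\db$ is nonnegative;

$\vartheta=$ the reflection $z\mapsto-\bar z$; $\tau_t=$ translation in time;

$C=(\Delta+m^2)^{-1}$, with $m>0$ fixed; all Wick ordering refers to $C$;

$K=$ a constant which may change from line to line;

``$\psi$ has $H\le E$'' means that $\psi$ lies in the corresponding spectral subspace.

\section{Vacuum States and their Fields}\label{sec-states}

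\subsection{Definition and Regularity}

\begin{deef}\label{def-vacuum}
A \textsf{vacuum state} for $P$ is a probability measure on $\mathcal S'(\mb R^2)$, with expectation $\ank{\cdot}$, such that:
\begin{enumerate}[(V1)]
\item it is invariant under all Euclidean isometries and is reflection positive;
\item for $1\le j<d$ the Wick powers $\wick{\phi^j}(f)$ exist as $L^2$ limits of their mollifications, and
\[
\ank{\exp\wick{\phi^j}(f)}\le\exp\Big(K\int\big(|f|+|f|^{d/(d-j)}\big)\Big);
\]
\item for polynomials $F$ in these variables, $\ank{\phi((\Delta+m^2)f)F}=\ank{\nabla_fF-\wick{P'(\phi)}(f)F}$, where $\nabla_f$ is the derivative in the direction $f$.
\end{enumerate}
A family of vacuum states is \textsf{bounded} if $K$ is uniform and $P$ stays in a compact set of polynomials of degree $d$ with positive leading coefficient.
\end{deef}

The half-Dirichlet states have these properties, with $K$ locally uniform in $P$ (\cite{GJ}, chapters 11 and 12). So do the pure states constructed for arbitrary $P$ in \cite{FS}, by the chessboard estimate and the DLR equations.

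A vacuum state defines a Wightman theory $(\mathcal H,\Omega,\phi)$ (\cite{OS}; \cite{GJ}, chapter 19). The vectors $\psi_F$ given by polynomials $F$ in the field, compactly supported in $\{t>0\}$, form a core for every power of the Hamiltonian $H$. Let $H_\pm\ge0$ generate the lightlike translations, with $H=H_++H_-$. For a sesquilinear form $A$ on the finite energy vectors, put
\[
D(a,b)=\me^{-aH_+-bH_-},\qquad \nrm{A}_{a,b}=\nrm{D(a,b)AD(a,b)} .
\]
This norm is nonincreasing in $a$ and $b$. We call $A$ a \textsf{field} if $\nrm{A}_{r,r}$ is finite and polynomially bounded as $r\to0$. By the $\phi$-bounds (\cite{GJ}, section 19.3), $\phi=\phi(0)$ is a field. Derivatives are given by $\partial A=-[H_+,A]$ and $\db A=-[H_-,A]$. For $\Re z_1<\dots<\Re z_n$ the correlation functions are
\begin{equation}\label{eqn-ordered}
\ank{A_1(z_1)\cdots A_n(z_n)}=\ank{\Omega,A_1D(a_2,b_2)A_2\cdots D(a_n,b_n)A_n\Omega},\qquad a_i=\bar b_i=z_i-z_{i-1}.
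\end{equation}
The right side is holomorphic in the \textsf{tube} $\{\Re a_i>0,\ \Re b_i>0\}$. Conjugation by a Lorentz \textsf{boost} multiplies $H_\pm$ by $s^{\pm1}$, fixes $\phi$, and therefore multiplies $J$ by $s$.

\begin{lemm}\label{lemm-reg}
\begin{enumerate}[(i)]
\item The functions $W_n(y)=\ank{\wick{\phi(y_1)\cdots\phi(y_n)}}$ are $C^1$ on $\mb C^n$.
\item If all $|y_i|\le r/2$, then $\nrm{\wick{\phi(y_1)\cdots\phi(y_n)}}_{r,r}\le K_{n,r}$, uniformly over bounded families.
\end{enumerate}
\end{lemm}

In (ii), the operator $\me^{-rH}R\me^{-rH}$ attached to a functional $R$ of the field in $\{|t|<r\}$ is the one with matrix elements $\ank{\overline{\vartheta\tau_rF'}\,R\,\tau_rF}$.

\begin{proof}
Let $C'$ be a smooth truncation of the kernel $C$ to the disc of radius $r/4$, equal to $C$ near $0$. Then $\delta=(\Delta+m^2)C'+e$ with $e\in C_c^\infty$. Subscripts will denote translates. Let $Y=\wick{\phi(y_2)\cdots\phi(y_n)}$, and let $Y_i$ omit the factor $\phi(y_i)$. By (V3), as distributions in $y$,
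\begin{equation}\label{eqn-ibp}
\ank{\wick{\phi(y_1)Y}F}=\sum_{i\ge2}(C'-C)(y_1-y_i)\ank{Y_iF}
+\big\langle Y\big(\nabla_{C'_{y_1}}+\phi(e_{y_1})-\wick{P'(\phi)}(C'_{y_1})\big)F\big\rangle .
\end{equation}
Suppose that $F$ is supported at distance more than $r/4$ from the $y_i$. Iterating gives $\ank{\wick{\phi(y_1)Y}F}=\ank{R_yF}$. Here $R_y$ is a polynomial, with coefficients continuous in $y$, in variables $\wick{\phi^j}(f)$ with $j<d$, and each $f$ is a product of translates of $C'$ and $e$. These $f$ depend continuously on $y$ in every $L^p$, $p<\infty$. By (V2), $W_n$ is continuous.

Now take $F=1$ in (\ref{eqn-ibp}). By Wick's theorem, $\ank{Y\wick{P'(\phi(w))}}$ is a sum of continuous functions times products of factors $C(w-y_i)$. As a function of $w$ it therefore depends continuously on $y$ in $L^3_{\rm loc}$. Since $\nabla C'\in L^{3/2}$, the derivative in $y_1$ is continuous. By symmetry we get (i).

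For (ii), bound $|R_y|$ by a constant times a finite sum of exponentials $\exp(\pm\wick{\phi^j}(f))$. By (V2) and H\"older's inequality, a product of $N$ successive reflections of $R_y$ in consecutive slabs of width $2r$ has $L^2$ norm at most $K^N$. The multiple reflection bound (\cite{GJ}, section 10.5) gives $\nrm{R_y}_{r,r}\le K$.
\end{proof}

By Wick's theorem, any expectation of a product of Wick monomials is a sum of products of covariances $C$ with one of the $C^1$ functions $W_n$. This also defines the correlation functions which contain $\Theta$.

\subsection{Products of Local Fields}

Two fields are \textsf{mutually local} if their real time translates commute at spacelike separation. This holds for covariant fields whose joint Euclidean correlation functions with $\phi$ are symmetric (\cite{Jost,OS}). For $\rho>0$ and $\rho/b<|\zeta|<a$, consider the time ordered product of $A$ at the complex point $(\zeta,\rho/\zeta)$ with $A'$ at the origin:
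\[
M_\rho(\zeta)=\begin{cases}
D(a,b)\,A'\,D(\zeta,\rho/\zeta)\,A\,D(a-\zeta,b-\rho/\zeta),&\Re\zeta>0,\\
D(a+\zeta,b+\rho/\zeta)\,A\,D(-\zeta,-\rho/\zeta)\,A'\,D(a,b),&\Re\zeta<0 .
\end{cases}
\]
On the circle $|\zeta|^2=\rho$ this is the Euclidean product $D(a,b)A(\zeta)A'(0)D(a,b)$.

\begin{lemm}\label{lemm-glue}
If $A$ and $A'$ are mutually local, then $M_\rho$ extends holomorphically to the annulus $\rho/b<|\zeta|<a$. For $4\rho/b\le|\zeta|\le a/4$ and every $N\in\mb N$,
\[
\nrm{M_\rho(\zeta)}\le K_N\sup_{0<\theta\le1}\theta^N\,\nrm{A}_{\theta|\zeta|,\,\theta\rho/|\zeta|}\,\nrm{A'}_{\theta|\zeta|,\,\theta\rho/|\zeta|},
\]
where $K_N$ depends only on $N$.
\end{lemm}

\begin{proof}
For $\zeta$ imaginary, $(\zeta,\rho/\zeta)$ is a real spacelike vector. Near it the two orderings have the same boundary values, and the edge of the wedge theorem gives the extension.

Fix $\zeta_0$ in the smaller annulus. On the circles $|\zeta|=R$ with $R=|\zeta_0|/2$ or $R=2|\zeta_0|$, the definition bounds $\nrm{M_\rho(\zeta)}$ by the product of the norms of $A$ and $A'$ at $(\theta|\zeta_0|,\theta\rho/|\zeta_0|)$, where $\theta=\frac14|\cos\arg\zeta|$. On these circles $|\zeta^2+R^2|=8R^2\theta$. Apply the maximum principle to $(\zeta^2+|\zeta_0|^2/4)^N(\zeta^2+4|\zeta_0|^2)^NM_\rho(\zeta)$ between them.
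\end{proof}

\section{The Stress Tensor}\label{sec-T}

\subsection{Energy Bounds and Construction}

\begin{lemm}\label{lemm-J}
There is a universal constant $K$ such that $\nrm{J}_{a,b}\le K/a$ for all $a>0$, $b\ge0$.
\end{lemm}

\begin{proof}
Let $f\in C_c^\infty(\mb R)$ be real, $\phi_t(f)=\int f(x)\phi(t+\ii x)\dd x$, and $Y=\phi_t(f)-\phi_0(f)$. Let $\psi=\psi_F$ be a unit vector and $X=\overline{\vartheta F}\,\tau_tF$. Multiplying $F$ by $\me^{\ii\phi_0(f)}$ preserves the norm of $\psi_F$, and $\me^{-tH}\le1$. Hence $\ank{X\me^{\ii Y}}\le1$.

Mixed second differences of step $t$ of a $C^1$ function are $o(t)$, and the variance of $Y$ for the free field is $t\nrm f_2^2+o(t)$. So lemma \ref{lemm-reg}(i) and Wick's theorem give
\[
\ank{XY^2}=t\nrm f_2^2+o(t),\qquad \ank{|X|^2Y^2}=O(t),\qquad\ank{Y^4}=o(t).
\]
In particular $\ank{|X||Y|^3}=o(t)$. Also $\ank X=1-t\ank{\psi,H\psi}+o(t)$ and $\ank{XY}=-t\ank{\psi,[H,\phi_0(f)]\psi}+o(t)$. Expanding the exponential, we find
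\[
\pm\ii[H,\phi_0(f)]\le H+\tfrac12\nrm f_2^2 .
\]
This extends to smooth vectors and to Schwartz functions $f$. Let $\Pi_E$ project onto $H\le E$. Optimizing over multiples of $f$ gives $\nrm{\Pi_E[H,\phi_0(f)]\Pi_E}\le\sqrt{2E}\nrm f_2$. The momentum is bounded by $H$, so we can remove the smearing by choosing $\hat f=1$ on $[-2E,2E]$ with $\nrm f_2\le K\sqrt E$. Thus $\nrm{\Pi_E[H,\phi]\Pi_E}\le KE$. Since $\me^{-rH}=\int_0^\infty r\me^{-rE}\Pi_E\,\dd E$, we get $\nrm{[H,\phi]}_{r,r}\le K/r$.

A boost gives $\nrm{[2H_++\frac12H_-,\phi]}_{2r,2r}\le K/r$, and a linear combination gives $\nrm J_{r,r}\le K/r$. A second boost gives $\nrm J_{a,b}=(r/a)\nrm J_{r,r}$ with $r=\sqrt{ab}$. Finally let $b\to0$.
\end{proof}

Let $\omega_\varepsilon(\zeta)=\varepsilon^{-2}\omega(\zeta/\varepsilon)$, where $\omega$ is a smooth radial probability density supported in $1\le|\zeta|\le2$. Put
\[
T_\varepsilon(z)=-2\pi\int\omega_\varepsilon(\zeta)J(z+\zeta)J(z)\,\dd^2\zeta .
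\]
No subtraction is needed, because the Wick contraction $-\partial^2C(\zeta)$ has angular mean zero. The subscript $\varepsilon$ is used in this sense only in the present section.

\begin{prop}\label{prop-T}
As $\varepsilon\to0$, $D(a,b)T_\varepsilon D(a,b)$ converges strongly for all $a,b>0$. The limit defines a hermitian field $T$, multiplied by $s^2$ under boosts, with
\begin{equation}\label{eqn-T-bound}
\nrm T_{a,b}\le K/a^2\qquad(a>0,\ b\ge0)
\end{equation}
for a universal $K$. On the light ray, that is for $\rho=0$, the product of two $J$'s is holomorphic in $\zeta\neq0$, and
\begin{equation}\label{eqn-ray-ope}
J(\zeta)J(0)=-\frac1{4\pi\zeta^2}-\frac{T}{2\pi}+O(\zeta).
\end{equation}
\end{prop}

\begin{proof}
Take $A=A'=J$ in lemma \ref{lemm-glue}. By lemma \ref{lemm-J}, $\nrm{M_\rho(\zeta)}\le K|\zeta|^{-2}$ for $4\rho/b\le|\zeta|\le a/4$. Since $\nrm J_{a,0}<\infty$, $M_\rho(\zeta)$ converges strongly off the imaginary axis as $\rho\to0$. By Vitali's theorem the limit $M_0$ is holomorphic for $0<|\zeta|<a/4$, with the same bound. By Cauchy's theorem,
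\begin{equation}\label{eqn-shift}
\oint_{|\zeta|=\sqrt\rho}\zeta^nM_\rho(\zeta)\frac{\dd\zeta}{2\pi\ii\zeta}
=\oint_{|\zeta|=a/5}\zeta^nM_\rho(\zeta)\frac{\dd\zeta}{2\pi\ii\zeta}
\longrightarrow\oint_{|\zeta|=a/5}\zeta^nM_0(\zeta)\frac{\dd\zeta}{2\pi\ii\zeta}.
\end{equation}
The left side is a Euclidean circle average. For $n=0$ we obtain the convergence of $T_\varepsilon$, the bound (\ref{eqn-T-bound}), and the constant term in (\ref{eqn-ray-ope}). This last description gives the behaviour under boosts. Reflection followed by complex conjugation sends $J(z)$ to $-J(\vartheta z)$, so $T$ is hermitian.

For $n=1,2$, average the left side of (\ref{eqn-shift}) over radii, and take matrix elements between vectors $\psi_F$. By lemma \ref{lemm-reg}(i), the Wick ordered part of $J(\zeta)J(0)$ contributes the $\zeta$-derivative of a continuous function. Its integral against $\omega_\varepsilon\zeta^n$ is $o(\varepsilon^{n-1})$. The contraction $-\partial^2C(\zeta)$ is $\zeta^{-2}$ times a radial function which tends to $-1/4\pi$. This gives the polar part in (\ref{eqn-ray-ope}).
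\end{proof}

We define $\bar T$ in the same way from $\db\phi$, so that $\nrm{\bar T}_{a,b}\le K/b^2$. Any configuration of distinct points has distinct times after a rotation. Hence the correlation functions of $\phi,J,T_\varepsilon,\bar T_\varepsilon$ converge locally uniformly, with their derivatives, at all distinct points. The limits are real analytic, symmetric and Euclidean covariant. The fields $\phi,J,T,\bar T$ have spins $0,1,2,-2$ and are mutually local.

\subsection{Ward Identities}

\begin{prop}\label{prop-ward}
\begin{enumerate}[(i)]
\item As forms, $\db T=-\pi\partial\Theta$ and $\partial\bar T=-\pi\db\Theta$.
\item Let $A(w)X$ be a product of the fields $\phi,J,T,\bar T$ at distinct points, where $A$ has spin $s_A$. Let $\xi\in C_c^\infty(\mb C,\mb C)$ be a divergence free vector field. Suppose that $\xi$ vanishes near the points of $X$ and equals $\alpha+\ii\beta(z-w)$ near $w$, with $\alpha\in\mb C$, $\beta\in\mb R$. Then
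\begin{equation}\label{eqn-ward}
\int\big\langle(\db\xi\,T+\partial\bar\xi\,\bar T)(z)A(w)X\big\rangle\,\dd^2z=-\pi\,(\alpha\partial_w+\bar\alpha\db_w+\ii\beta s_A)\ank{A(w)X}.
\end{equation}
\end{enumerate}
\end{prop}

Such a $\xi$ exists in any disc around $w$, as one sees by cutting off a stream function.

\begin{proof}
Let $Z=\prod_j\phi(w_j)$, and let $Z_j$ omit the $j$-th factor. By (V3), $4\db J=\wick{U'(\phi)}$ in correlation functions, up to a term $-\delta(\cdot-w_j)Z_j$ for each $j$. Since $\omega_\varepsilon$ vanishes near $0$, we get as distributions in $z$
\begin{align*}
\db\ank{T_\varepsilon(z)Z}={}&-\frac\pi2\int\omega_\varepsilon(\zeta)\big\langle\big(\wick{U'}(z+\zeta)J(z)+J(z+\zeta)\wick{U'}(z)\big)Z\big\rangle\dd^2\zeta\\
&+\frac\pi2\sum_j\int\omega_\varepsilon(\zeta)\big(\delta(z+\zeta-w_j)\ank{J(z)Z_j}+\delta(z-w_j)\ank{J(z+\zeta)Z_j}\big)\dd^2\zeta .
\end{align*}
The second line tends to $\pi\sum_j\delta(z-w_j)\partial_{w_j}\ank Z$.

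Apply Wick's theorem to the products $J\wick{U'}$ in the first line. The expectation of a Wick monomial times $Z$ is a sum of $C^1$ functions times covariances, and each $w_j$ occurs in at most one covariance. As $\nabla C\in L^1_{\rm loc}$, the Wick ordered part of the integral converges in $L^1_{\rm loc}$ to $2\partial\ank{\wick U(z)Z}$. The contracted part is
\[
\int\omega_\varepsilon(\zeta)\,\partial C(\zeta)\,\big\langle\big(\wick{U''}(z)-\wick{U''}(z+\zeta)\big)Z\big\rangle\,\dd^2\zeta .
\]
Since $\partial C(\zeta)=-1/(4\pi\zeta)+o(1)$, it tends to $\frac1{4\pi}\partial\ank{\wick{U''}(z)Z}$. Therefore
\[
\db\ank{T_\varepsilon(z)Z}\longrightarrow-\pi\partial\ank{\Theta(z)Z}+\pi\sum_j\delta(z-w_j)\partial_{w_j}\ank Z .
\]
This and its complex conjugate give (i). Now test against $\xi$ and add the complex conjugate. The terms containing $\Theta$ cancel, because $\partial\xi+\db\bar\xi=0$. So the integral in (\ref{eqn-ward}), with $Z$ in place of $A(w)X$, equals $-\pi\sum_j(\xi(w_j)\partial_{w_j}+\bar\xi(w_j)\db_{w_j})\ank Z$ whenever $\xi$ is an infinitesimal rigid motion near each $w_j$. Differentiating in the $w_j$, averaging over small circles and passing to the limit gives (ii).
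\end{proof}

\section{Currents on a Light Ray}\label{sec-ray}

The goal of this section is theorem \ref{thrm-decay}. We measure the central charge seen by a unit vector $\psi$ of finite energy through
\[
c(\psi;a,b)=32a^4\nrm{D(a,b)T\psi}^2 .
\]
It is nonincreasing in $b$. It is unchanged if $(a,b)$ is replaced by $(sa,b/s)$ and $\psi$ is boosted accordingly. For the vacuum of the massless free field it equals $1$.

\subsection{Modes and the Sugawara Bound}\label{sec-modes}

Let $\mathcal K$ be a Hilbert space with a self-adjoint operator $H_+\ge0$. We consider forms with $\nrm{\me^{-aH_+}A\me^{-aH_+}}\le Ka^{-N}$, and put $A(\zeta)=\me^{-\zeta H_+}A\me^{\zeta H_+}$. Write $A(\ii u)=\int\me^{-\ii up}\hat A(p)\dd p$ and $A[f]=\int f(p)\hat A(p)\dd p$ for $f\in C_c^\infty(\mb R)$. The operator $A[f]$ preserves the vectors with bounded $H_+$, and changes $H_+$ by an amount in the support of $f$.

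We write $A(\zeta)A'(0)\sim\sum_nO_n\zeta^{-n-1}$ if the time ordered product extends holomorphically to $\zeta\ne0$ between such vectors, with this polar part. The jump across the imaginary axis is the commutator. So $A(\ii u)$ commutes with $A'$ for $u\ne0$, and
\begin{equation}\label{eqn-modes}
[\hat A(p),A']=-\sum_n\frac{p^n}{n!}O_n .
\end{equation}

\begin{lemm}\label{lemm-comm}
If $A^*=\pm A$ and all $A[f]$ commute with each other, then $A$ commutes with $H_+$.
\end{lemm}

\begin{proof}
Let $f$ be supported in $p<0$ and $N=A[f]$. Every vector with bounded $H_+$ is killed by a power of $N$. Since $N$ commutes with $N^*$, we have $\nrm{N^*N\psi}=\nrm{N^2\psi}$, so $N^2\psi=0$ implies $N\psi=0$. Thus $N=0$, and by taking adjoints $\hat A$ is supported at $0$. The matrix elements of $A(\ii u)$ are then bounded polynomials in $u$, hence constant.
\end{proof}

\begin{lemm}\label{lemm-sugawara}
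Let $J=-J^*\ne0$ and $T=T^*$ be forms as above. Suppose that $T(\ii u)$ commutes with $T$ for $u\neq 0$, and that
\[
J(\zeta)J(0)\sim-\frac{B}{4\pi\zeta^2}+\frac{B'}{\zeta},\qquad
T(\zeta)J(0)\sim\frac{Q}{\zeta^3}+\frac J{\zeta^2}+\frac{\partial J}\zeta,
\]
where $B$ and $Q$ are bounded operators. Then for every $\delta>0$ there is a unit vector $\psi$ with bounded $H_+$ such that
\[
\liminf_{a\to0}32a^4\nrm{\me^{-aH_+}T\psi}^2>1-\delta .
\]
\end{lemm}

\begin{proof}
Taking adjoints in (\ref{eqn-modes}) shows that $B$ and $Q$ are self-adjoint. By the Jacobi identity they commute with $J(\ii u)$ and $T(\ii u)$ for $u\ne0$. So they commute with their own translates for $u\ne0$, and for all $u$ by continuity. By lemma \ref{lemm-comm} they are translation invariant, and therefore commute with $J$ and $T$. Antisymmetry of the commutator now gives $B'=0$. By (\ref{eqn-modes}),
\begin{equation}\label{eqn-algebra}
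[\hat J(p),J]=\frac{pB}{4\pi},\qquad[\hat J(q),T]=-qJ+\frac{q^2}2Q,\qquad[\hat J(p),[\hat J(q),T]]=-\frac{pqB}{4\pi}.
\end{equation}

Suppose $B=0$. By lemma \ref{lemm-comm}, $J$ is translation invariant, so it commutes with $T(\ii u)$ for all $u$. The whole polar part of $T(\zeta)J(0)$ then vanishes, and $J=0$. This is excluded.

So we can choose a unit vector $\psi$ with $H_+\le E$ for some $E$, lying in a narrow spectral subspace of $B$ away from $0$, such that $\ank{\psi,B\psi}^2>(1-\delta)\nrm{B\psi}^2$. Let $f$ be real and supported in $p>E$, and put $v=J[f]^2\psi$. The modes $\hat J(-p)$ with $p>E$ kill $\psi$. Hence (\ref{eqn-algebra}) gives
\[
\nrm v=\frac{\sqrt2}{4\pi}\Big(\int pf^2\Big)\nrm{B\psi},\qquad
|\ank{v,\me^{-aH_+}T\psi}|=\frac1{4\pi}\Big(\int pf\me^{-ap}\Big)^2|\ank{\me^{-aH_+}\psi,B\psi}| .
\]
Let $f\to\me^{-ap}1_{p>E}$ and use the Cauchy--Schwarz inequality:
\[
\nrm{\me^{-aH_+}T\psi}\ge\frac{|\ank{\me^{-aH_+}\psi,B\psi}|}{\sqrt2\,\nrm{B\psi}}\int_E^\infty p\me^{-2ap}\dd p .
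\]
The integral is asymptotic to $1/(4a^2)$, which proves the lemma.
\end{proof}

\subsection{Loss of Central Charge at Unit Distance}

\begin{lemm}\label{lemm-UV}
Let $\psi_j$ be unit vectors of finite energy in the Hilbert spaces of any vacuum states, with $H_+\le\delta_j\to0$. Then $c(\psi_j;1,0)\to1$. In particular $c(\Omega;1,0)=1$.
\end{lemm}

\begin{proof}
Use subsection \ref{sec-modes} with $\mathcal K=\mathcal H$. By (\ref{eqn-ray-ope}), $[\hat J(p),J]=p/4\pi$. Consider $\ank{\psi_j,J(\zeta_1)\cdots J(\zeta_4)\psi_j}$ with increasing $\Re\zeta_i$. Fix a small $\delta>0$. Multiply the modes of the first factor by a smooth cutoff supported in $p<-\delta$ and equal to $1$ on $[-1/\delta,-2\delta]$. By lemma \ref{lemm-J}, the compression of $J$ to $H_+\le E$ has norm at most $KE$, so the error is $O(\delta)$ for large $j$. The cut off factor kills $\psi_j$. Commute it to the right, and treat the remaining two point functions in the same way. Letting $j\to\infty$ and then $\delta\to0$, we see that the four point function converges to that of the free massless current.

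By (\ref{eqn-shift}), $\nrm{\me^{-H_+}T\psi_j}^2$ is a double contour integral of such four point functions, with a uniformly bounded integrand. So it converges to its free value $1/32$.
\end{proof}

\begin{prop}\label{prop-drop}
For every bounded family of vacuum states there is $\delta>0$ such that $c(\psi;1,1)\le1-\delta$ for all unit vectors $\psi$ with $H_+\le\delta$ and $H_-\le\delta$.
\end{prop}

\begin{proof}
Otherwise there are states and unit vectors $\psi_j$ with energies tending to $0$ and $c(\psi_j;1,1)\ge1-o(1)$. By lemma \ref{lemm-UV},
\[
\nrm{(1-\me^{-2H_-})^{1/2}\me^{-H_+}T\psi_j}\to0 .
\]
Pass to the ultraproduct (appendix \ref{app-ultra}). The forms $T$, $\bar T$ and $\Theta$ survive, by (\ref{eqn-T-bound}) and lemma \ref{lemm-reg}(ii). We obtain a unit vector $\psi$ with $H\psi=0$ and $H_-\me^{-H}T\psi=0$. Put $v_r=\me^{-rH}\Theta\psi$. By proposition \ref{prop-ward}(i),
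\[
\pi H_+v_1=-H_-\me^{-H}T\psi=0,\qquad \pi H_-v_1=-H_+\me^{-H}\bar T\psi .
\]
Thus $H_-v_1$ lies both in the kernel and in the range of $H_+$, so it is zero. Hence $Hv_1=0$ and $v_r$ does not depend on $r$.

On the other hand, apply Wick's theorem to $\Theta(-r)\Theta(r)$, and bound each Wick monomial in the norm $\nrm\cdot_{1,1}$ by lemma \ref{lemm-reg}(ii). If $u>0$ is the limit of the leading coefficients, we get for $r\le1/2$
\[
\nrm{v_r}^2=d!\,u^2C(2r)^d+O\big((1+C(2r))^{d-1}\big).
\]
This diverges as $r\to0$, a contradiction.
\end{proof}

\subsection{Absence of Massless Currents}

\begin{prop}\label{prop-no-current}
For every bounded family of vacuum states there are $\kappa>0$ and $K<\infty$ such that $\nrm J_{1,b}\le Kb^{-\kappa}$ for all $b>0$.
\end{prop}

\begin{proof}
Put $\nu(b)=\nrm J_{1,b}$. Then $\nu\le K$ by lemma \ref{lemm-J}, and $\nrm J_{a,b}=\nu(ab)/a$ by a boost. Suppose the proposition fails.

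\textbf{Step 1: rescaling.} For each $j\ge2$ there is a state of the family for which $b^{1/j}\nu(b)$ exceeds $2j$ somewhere. Taking a near maximum of this function on a bounded interval, we find $b_j$ such that
\[
b_j^{1/j}\nu(b_j)\ge j,\qquad \nu(b)\le2(b_j/b)^{1/j}\nu(b_j)\quad\text{for }b\le b_j .
\]
Put $\lambda_j^2=b_j/j$, which tends to infinity. In the $j$-th theory, replace $H_\pm,T,\bar T,J$ by $\lambda_jH_\pm$, $\lambda_j^2T$, $\lambda_j^2\bar T$, $\lambda_jJ/\nu(b_j)$. This preserves locality, the identity (\ref{eqn-ward}), and the bounds on $T$ and $\bar T$. Moreover,
\[
\nrm J_{a,b}\le\frac4a\max\big(1,(ab)^{-1/j}\big),\qquad\nrm J_{1,j}=1 .
\]
Pass to the ultraproduct. Let $\mathcal K=\ker H_-$, with orthogonal projection $\mathsf E$. Bounded sequences of the form $D(\frac12,j-1)\psi_j$ define vectors of $\mathcal K$. So $\nrm J_{1,j}=1$ implies $\mathsf EJ\mathsf E\ne0$.

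\textbf{Step 2: products on $\mathcal K$.} Apply lemma \ref{lemm-glue} with $N=5$ in the $j$-th theory and pass to the limit. A vector of $\mathcal K$ with bounded $H_+$ equals $D(a,b)\me^{aH_+}\psi$ for all $a,b$. So between such vectors the products at $(\zeta,\rho/\zeta)$ are holomorphic for all $\zeta\ne0$. When sandwiched by $\me^{-aH_+}$ with $a\ge4|\zeta|$, the products $JJ$, $TJ$, $TT$ and $\bar TJ$ are bounded respectively by
\begin{equation}\label{eqn-four-bounds}
K|\zeta|^{-2},\qquad K|\zeta|^{-3},\qquad K|\zeta|^{-4},\qquad K|\zeta|^{-1}|\rho/\zeta|^{-2},
\end{equation}
with $K$ independent of $a$ and $\rho$. As $\rho\to\infty$, $\me^{-(\rho/\zeta)H_-}\to\mathsf E$ strongly for $\Re\zeta>0$. By Vitali's theorem, the products of the compressions $\mathsf EJ\mathsf E$ and $\mathsf ET\mathsf E$ are holomorphic in $\zeta\ne0$ and obey the first three bounds. In particular, the poles of $JJ$ and $TJ$ have orders at most $2$ and $3$, and their leading coefficients are bounded operators.

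\textbf{Step 3: the Ward identity on $\mathcal K$.} Replacing $(H_-,\bar T)$ by $(sH_-,s^2\bar T)$ amounts to a boost followed by a dilation, so it preserves (\ref{eqn-ward}). Take $A=J$ and $w=0$. By density and lemma \ref{lemm-glue}, the identity holds between finite energy vectors, and it passes to the ultraproduct. Between vectors of $\mathcal K$ with bounded $H_+$, where $\db J=0$, it reads
\[
\int\big(\db\xi(z)\,T(z,s\bar z)+\partial\bar\xi(z)\,s^2\bar T(z,s\bar z)\big)J(0)\,\dd^2z=-\pi(\alpha\,\partial J+\ii\beta J).
\]
Here $(z,s\bar z)$ is the point $(\zeta,\rho/\zeta)$ with $\rho=s|z|^2$. By (\ref{eqn-four-bounds}) the integrand is bounded uniformly in $s$.

The term with $\bar T$ tends to $0$ as $s\to\infty$, for $\Re z\ne0$. Indeed, for $r>0$ the vectors $s^2D(r,sr)\bar T\psi$ are bounded. They are orthogonal to $\mathcal K$, since $\nrm{\bar T}_{a,b}\le K/b^2$ forces $\mathsf E\bar T\mathsf E=0$. The vectors with which they are paired converge in norm to a vector of $\mathcal K$.

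So in the limit $\int\db\xi(z)\,T(z)J(0)\,\dd^2z=-\pi(\alpha\,\partial J+\ii\beta J)$ for the compressed fields. The left side is $-\pi$ times the residue of $(\alpha+\ii\beta z)T(z)J(0)$. Therefore the simple and double poles of $T(z)J(0)$ have coefficients $\partial J$ and $J$. The compressed fields satisfy all the hypotheses of lemma \ref{lemm-sugawara}.

\textbf{Step 4: contradiction.} After a boost and the rescaling, proposition \ref{prop-drop} says that in the $j$-th theory
\[
c\big(\psi;a,1/(\lambda_j^2a)\big)\le1-\delta\qquad\text{if }\psi\text{ has }H_+\le\delta/a,\ H_-\le\delta\lambda_j^2a .
\]
Since $c$ is nonincreasing in $b$ and $\lambda_j\to\infty$, every unit vector $\psi\in\mathcal K$ with $H_+\le\delta/(2a)$ satisfies $32a^4\nrm{\me^{-aH_+}\mathsf ET\psi}^2\le1-\delta$. This contradicts lemma \ref{lemm-sugawara}.
\end{proof}

\begin{proof}[Proof of theorem \ref{thrm-decay}]
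By proposition \ref{prop-no-current}, $\nrm J_{r,r}\le Kr^{-1-2\kappa}$, and by reflection the same holds for $\db\phi$. Hence $\nrm{H\me^{-rH}\phi\Omega}\le Kr^{-1-2\kappa}$. Let $\Pi_0$ project onto $\ker H$. Integrating from $r$ to $\infty$ gives $\nrm{(\me^{-rH}-\Pi_0)\phi\Omega}\le Kr^{-2\kappa}$. The square of this norm is $G(2r)-G(\infty)$. In a pure state $\ker H=\mb C\Omega$, so $G(\infty)=0$.
\end{proof}

\section{The Virasoro Algebra at Large Distances}\label{sec-vir}

From now on we fix a pure vacuum state.

\subsection{Scaling Limits}

The bound (\ref{eqn-T-bound}) is unchanged when $(H_\pm,T)$ is replaced by $(\lambda H_\pm,\lambda^2T)$. So the correlation functions of $T_\lambda$ and $\bar T_\lambda$ are bounded on compact subsets of the tube, uniformly in $\lambda$. By Montel's theorem and rotation covariance, they converge along subsequences, with all derivatives, locally uniformly at distinct points. In section \ref{sec-field} we obtain the same with $\phi_\lambda$ included. We call a limit of either kind a \textsf{scaling limit}.

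A scaling limit is real analytic, symmetric, Euclidean covariant and reflection positive, and satisfies (\ref{eqn-ward}). Reflection positivity gives it a Hilbert space with a contraction semigroup $\me^{-tH}$. We use the following form of the Reeh--Schlieder property.

\begin{lemm}\label{lemm-RS}
In a scaling limit, let $A$ be a linear combination of derivatives and contour integrals of products of fields, located in a closed disc in $\{t>0\}$. If $A\Omega=0$, then $\ank{AX}=0$ for all products $X$ of fields outside the disc.
\end{lemm}

\begin{proof}
This is clear if $X$ is located in $\{t<0\}$. The function $\ank{AX}$ is real analytic on the space of configurations of distinct points outside the disc, which is connected.
\end{proof}

For $T$ alone no subsequence is needed. By a boost, the ordered correlation function of $T_\lambda$ is (\ref{eqn-ordered}) with $D(a_i,\lambda^2b_i)$ in place of $D(a_i,b_i)$. Let $\mathsf E$ now project onto $\ker H_-\subset\mathcal H$. Using (\ref{eqn-T-bound}) with $b=0$, we find
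\begin{equation}\label{eqn-chiral}
\lim_{\lambda\to\infty}\ank{T_\lambda(z_1)\cdots T_\lambda(z_n)}
=\ank{\Omega,T\,\mathsf E\me^{-(z_2-z_1)H_+}T\cdots\mathsf E\me^{-(z_n-z_{n-1})H_+}T\Omega}.
\end{equation}
This limit is homogeneous of degree $-2n$. For $n=2$ it equals $c/(2(z_1-z_2)^4)$, where $c=\lim_{b\to\infty}c(\Omega;1,b)$. By proposition \ref{prop-drop}, $0\le c<1$.

\begin{prop}\label{prop-ope}
In every scaling limit, $T$ is holomorphic, $\bar T$ is antiholomorphic, and the residue of $T(z)$ at a field $A(w)$ is $\partial A(w)$. Moreover,
\begin{equation}\label{eqn-vir-ope}
T(z)T(w)=\frac{c/2}{(z-w)^4}+\frac{2T(w)}{(z-w)^2}+\frac{\partial T(w)}{z-w}+O(1),
\end{equation}
and $\ank{T(z)X}=O(z^{-3})$ as $z\to\infty$ for every product of fields $X$.
\end{prop}

\begin{proof}
The two point function of $T$ is holomorphic, so $\db T(z)\Omega$ has norm zero. By lemma \ref{lemm-RS}, $\db T=0$. Likewise $\partial\bar T=0$. By Stokes' theorem, (\ref{eqn-ward}) with $\beta=0$ and $\alpha=1,\ii$ now gives the residue.

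Expand $T(z)T(w)=\sum_nO_n(w)(z-w)^{-n}$. By homogeneity, $\nrm{O_n(w)\Omega}$ is proportional to $(\Re w)^{n-4}$. It is also nonincreasing in $\Re w$. So $O_n=0$ for $n>4$, and $O_4(w)\Omega$ has zero energy. By (\ref{eqn-chiral}), the vectors generated by $T$ embed isometrically in $\ker H_-\subset\mathcal H$, with Hamiltonian $H_+$. Since the state is pure, $O_4\Omega$ is a multiple of $\Omega$. Hence $O_4=c/2$ by lemma \ref{lemm-RS}.

Symmetry in $z$ and $w$ gives $O_3=0$ and $O_1=\frac12\partial O_2$. We know that $O_1=\partial T$. So the vector $(O_2-2T)(w)\Omega$ does not depend on $w$, while its norm is proportional to $(\Re w)^{-2}$. It therefore vanishes, and (\ref{eqn-vir-ope}) follows.

Finally, choose the time direction along $z$. Then $\ank{T(z)X}$ is the scalar product of $\me^{-|z|H/2}T\Omega$ with a vector $\me^{-tH}X\Omega$, where $X$ has been translated into $\{t>0\}$ and $t=|z|/2-O(1)$. The first vector has norm $K|z|^{-2}$ and is orthogonal to $\ker H$. The second is bounded uniformly in the direction, and converges to a vector of $\ker H$. Thus $\ank{T(z)X}$ is $O(z^{-2})$, and is $o(z^{-2})$ along rays. Being holomorphic near infinity, it is $O(z^{-3})$.
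\end{proof}

\subsection{Quantization and the Sum Rule}

\begin{proof}[Proof of theorem \ref{thrm-vir}]
By Liouville's theorem, proposition \ref{prop-ope} determines the functions (\ref{eqn-chiral}) recursively. They are the vacuum correlation functions of the Virasoro algebra with central charge $c$, and these are M\"obius covariant. Map $\{t>0\}$ onto the unit disc. Reflection positivity then says that the invariant hermitian form on the vacuum module is positive semidefinite. Since $c<1$, proposition \ref{prop-rep}(i) gives $c=c_k$.

Write $\ank{T\Omega,D(1,b)T\Omega}=\gamma(b)/2$. Then $\gamma$ is convex and decreasing, $\gamma(0)=1$ by lemma \ref{lemm-UV}, and $\gamma(\infty)=c$. By rotation invariance and analytic continuation, $\ank{\Theta\Omega,D(a,b)\Theta\Omega}=\ank\Theta^2+\Gamma(ab)$ for some function $\Gamma$. It is convex and decreases to $0$. Proposition \ref{prop-ward}(i) gives $H_-T\Omega=-\pi H_+\Theta\Omega$, so $\gamma''(b)=2\pi^2b^2\Gamma''(b)$. By Tonelli's theorem,
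\[
1-c=\int_0^\infty b\gamma''(b)\,\dd b=2\pi^2\int_0^\infty b^3\Gamma''(b)\,\dd b=12\pi^2\int_0^\infty b\,\Gamma(b)\,\dd b .
\]
With $b=|z|^2$ this is (\ref{eqn-sum-rule}).
\end{proof}

\section{The Scaling Limit of the Field}\label{sec-field}

We prove theorem \ref{thrm-phi4} in the following more general form.

\begin{thrm}\label{thrm-general}
Consider a pure vacuum state, for any $P$, with $\int G(|z|)\,\dd^2z=\infty$. Suppose that for every $n$
\begin{equation}\label{eqn-gauss}
\Big|\Big\langle\prod_{i=1}^{2n}\big(\phi(z_i)-\ank\phi\big)\Big\rangle\Big|\le K_n\sum_{\text{pairings}}\ \prod_{\{i,j\}}G(|z_i-z_j|).
\end{equation}
Then all the conclusions of theorem \ref{thrm-phi4} hold, with the $k$ of theorem \ref{thrm-vir}.
\end{thrm}

The function $G$ is positive and decreasing. Fix $\eta_0\in(2,4)$ with $\eta_0/4\notin\Kac_k$. Call $\lambda$ a \textsf{record} if $r^{\eta_0}G(r)\le\lambda^{\eta_0}G(\lambda)$ for all $r\le\lambda$. The function $r^{\eta_0}G(r)$ tends to $0$ at $0$, and is unbounded because $\int G=\infty$. So the records form a closed unbounded set. At a record,
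\begin{equation}\label{eqn-record}
G(\lambda r)/G(\lambda)\le\max(1,r^{-\eta_0}).
\end{equation}
Until further notice, scaling limits are taken along records.

\subsection{Bounds on Mixed Correlation Functions}

We have no operator bound on $\phi_\lambda$ which is uniform in $\lambda$. The next lemma replaces it. In it, $H_\pm$ are multiplied by $\lambda$.

\begin{lemm}\label{lemm-mixed}
For each $\lambda$ in some set, let $\varphi_\lambda$ be a real multiple of $\phi_\lambda$ whose two point function is at most $\max(1,r^{-\eta_0})$. Then, for every word $A_1,\dots,A_n$ in $\varphi_\lambda,T_\lambda,\bar T_\lambda$, the vectors
\[
\Psi=D(a_1,b_1)A_1D(a_2,b_2)A_2\cdots D(a_n,b_n)A_n\Omega
\]
are bounded on compact subsets of the tube, uniformly in $\lambda$.
\end{lemm}

\begin{proof}
We use induction on $n$. Adding $T_\lambda$ or $\bar T_\lambda$ on the left is harmless, by (\ref{eqn-T-bound}). It remains to show that if $\Psi$ is locally uniformly bounded, then so is $Y\Psi$, where $Y=\me^{-\delta H}\varphi_\lambda\me^{-\delta H}$ and $\delta>0$ is fixed. For each $\lambda$, $Y$ is a bounded self-adjoint operator.

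Choose a small ball $\mathcal B$ of time ordered Euclidean configurations for $\Psi$, in which all the stress tensors have $x>1$ and all the $\varphi_\lambda$ have $x<0$. On $\mathcal B$, the number $\ank{\Psi,Y^{2N}\Psi}$ is a correlation function at distinct points, and the line $x=\frac12$ separates its stress tensors from its factors $\varphi_\lambda$. By reflection positivity in this line, its square is at most the product of a correlation function of stress tensors alone and one of $\varphi_\lambda$ alone. Both are bounded, by (\ref{eqn-T-bound}) and (\ref{eqn-gauss}). Hence, for all $N$ and $s\ge1$,
\[
\nrm{1_{\{|Y|>s\}}\Psi}\le K_Ns^{-N}\qquad\text{on }\mathcal B .
\]
The vector $1_{\{|Y|>s\}}\Psi$ is holomorphic in the tube and locally bounded there, uniformly in $s$ and $\lambda$. The Euclidean configurations form a maximally totally real subspace. By the two constants theorem, on each compact subset of the tube this vector is bounded by $K_N's^{-\theta N}$, where $\theta>0$ depends only on the compact set and on $\mathcal B$. Choose $N>2/\theta$ and sum over dyadic $s$.
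\end{proof}

By (\ref{eqn-record}), scaling limits which include $\phi_\lambda$ exist along subsequences of records. Fix one. For a field $A$ define
\[
(L_nA)(w)=\frac1{2\pi\ii}\oint(z-w)^{n+1}T(z)A(w)\,\dd z
\]
on a small circle around $w$. Let $\mathcal V$ be the space spanned by the fields $L_{n_1}\cdots L_{n_l}\phi$, modulo those whose correlation functions all vanish. By proposition \ref{prop-ope}, $\mathcal V$ is a Virasoro module of central charge $c_k$, on which $L_{-1}=\partial$.

\begin{lemm}\label{lemm-pole}
$L_n\phi=0$ for $n\ge2$.
\end{lemm}

\begin{proof}
For $0<\varepsilon<1/2$, the field $\varepsilon^{\eta_0/2}\phi_\lambda(\varepsilon\,\cdot)$ satisfies the hypothesis of lemma \ref{lemm-mixed} at the scale $\varepsilon\lambda$, by (\ref{eqn-record}). Its correlation functions with $T_{\varepsilon\lambda}$ are therefore locally bounded at distinct points, uniformly in $\varepsilon$ and $\lambda$. In the limit this gives $\nrm{T(2\varepsilon+z)\phi(2\varepsilon)\Omega}\le K\varepsilon^{-2-\eta_0/2}$ for $|z|=\varepsilon$. Hence
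\[
\nrm{(L_n\phi)(1)\Omega}\le\nrm{(L_n\phi)(2\varepsilon)\Omega}\le K\varepsilon^{n-\eta_0/2}.
\]
Let $\varepsilon\to0$ and use lemma \ref{lemm-RS}.
\end{proof}

\subsection{The Virasoro Modules at a Point and at Infinity}

\begin{prop}\label{prop-modules}
\begin{enumerate}[(i)]
\item $\mathcal V$ is a direct sum of modules $L(c_k,h)$ with $h\in\Kac_k$.
\item $\ank{T(z)X}=O(z^{-4})$ as $z\to\infty$, for every product of fields $X$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) By lemma \ref{lemm-pole} and the Virasoro relations, each element of $\mathcal V$ is killed by $L_n$ for large $n$. So $\mathcal V$ is a weak module over the universal Virasoro vertex algebra. The vertex operator of a vector $v$ of this algebra is a combination of iterated normal ordered products of derivatives of $T$. In correlation functions it is the corresponding combination $v(z)$ of contour integrals of $T$'s around $z$. If $v$ lies in the maximal ideal, it has norm zero, so $v(z)\Omega=0$. By lemma \ref{lemm-RS}, $v(z)$ vanishes in all correlation functions. Thus $\mathcal V$ is a weak $L(c_k,0)$-module, and proposition \ref{prop-rep}(ii) applies.

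(ii) We repeat this argument at infinity. In the coordinate $\zeta=1/z$, the field $T'(\zeta)=\zeta^{-4}T(1/\zeta)$ satisfies (\ref{eqn-vir-ope}). Starting from the functional $\ell_0(X)=\ank X$, define
\[
(L_n'\ell)(X)=\frac1{2\pi\ii}\oint\zeta^{n+1}\ell\big(T'(\zeta)X\big)\,\dd\zeta
\]
on small circles around $\zeta=0$. This gives a Virasoro module generated by $\ell_0$. By proposition \ref{prop-ope}, $\ank{T'(\zeta)X}$ has at most a simple pole at $0$. So $L_n'\ell_0=0$ for $n\ge0$, and the module has highest weight $0$.

The correlation functions of $T'$ alone are those of $T$, by M\"obius covariance of the Virasoro vacuum. So the vertex operators of the maximal ideal, formed with $T'$ at a point $\zeta\ne0$, again have norm zero and vanish by lemma \ref{lemm-RS}. By proposition \ref{prop-rep}(ii) our highest weight module is completely reducible, hence equal to $L(c_k,0)$. In that module $L'_{-1}\ell_0=0$. This removes the simple pole and proves (ii).
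\end{proof}

\begin{prop}\label{prop-primaries}
In a scaling limit along records, $\phi=\sum_h\phi_h$ is a finite sum of nonzero primary fields, with distinct weights $h\in\Kac_k$ satisfying $4h<\eta_0$. Its two point function is $\sum_hg_hr^{-4h}$, with $g_h>0$ and $\sum_hg_h=1$.
\end{prop}

\begin{proof}
By proposition \ref{prop-modules}(i), $\phi$ is a finite sum of nonzero eigenvectors $\phi_h$ of $L_0$, with distinct eigenvalues $h\ge0$. Each $\phi_h$ is a real polynomial in $L_0$ applied to $\phi$. It is therefore a scalar under rotations, and hermitian under reflection. By lemma \ref{lemm-RS} its two point function is strictly positive.

By proposition \ref{prop-modules}(ii), the residues of $z^l\ank{T(z)\phi_h(w_1)\phi_{h'}(w_2)}$ add up to zero for $l=0,1,2$. The case $l=1$, together with Euclidean invariance, gives
\[
\ank{\phi_h(w_1)\phi_{h'}(w_2)}=g_{hh'}|w_1-w_2|^{-2(h+h')}.
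\]
The most singular term of $\ank{\phi\phi}$ is then $g_{hh}r^{-4h}$ for the largest $h$. By (\ref{eqn-record}), $4h\le\eta_0<4$. In a direct sum of modules $L(c_k,h)$ with $h\ge0$, an eigenvector of $L_0$ with eigenvalue less than $1$ is a highest weight vector. So each $\phi_h$ is primary and $h\in\Kac_k$, whence $4h\neq\eta_0$. The case $l=2$ now gives $g_{hh'}=0$ for $h\ne h'$.
\end{proof}

\subsection{Conformal Invariance}

\begin{proof}[Proof of theorem \ref{thrm-general}]
Put $\eta(\lambda)=-\lambda G'(\lambda)/G(\lambda)$. Along a sequence of records which defines a scaling limit, $\eta(\lambda r)$ converges with its derivatives to
\[
\eta_\infty(r)=\frac{\sum_h4h\,g_hr^{-4h}}{\sum_hg_hr^{-4h}}<\eta_0 .
\]
Hence $\eta(\lambda)<\eta_0$ at all large records. The set of records is closed and unbounded, and contains a right neighbourhood of each of its large elements. So every large $\lambda$ is a record. This proves (ii) of theorem \ref{thrm-phi4}.

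Each function $\eta_\infty$ either has strictly negative derivative everywhere, or is a constant in $4\Kac_k$. Suppose $\liminf\eta<\limsup\eta$, and choose a level between them which is not in $4\Kac_k$. There are $\lambda_j\to\infty$ at which $\eta$ equals this level and $\eta'\ge0$. A scaling limit along these $\lambda_j$ fits neither alternative. So $\eta(\lambda)$ converges, and its limit is $4h$ for some $h\in\Kac_k$. This proves (i), and shows that $\phi$ is primary of weight $h$ in every scaling limit. Theorem \ref{thrm-decay} gives $h>0$, and $\int G=\infty$ gives $h\le\frac12$. Since $\Kac_2=\{0\}$, we have $k\ge3$.

We now know all the polar parts of $\ank{T(z)X}$, and Liouville's theorem gives (\ref{eqn-BPZ}). For $X=\prod_j\phi(w_j)$, proposition \ref{prop-modules}(ii) gives
\[
\sum_j\big(w_j^{l}\partial_{w_j}+lh\,w_j^{l-1}\big)\ank X=0,\qquad l=0,1,2 .
\]
Since $\ank X$ is real, the conjugate equations also hold. Together they are the infinitesimal form of (\ref{eqn-mobius}). The M\"obius maps with no pole at the $w_j$ form a connected set, so (\ref{eqn-mobius}) follows.

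Finally, suppose that the four point function obeyed Wick's rule. The vectors $\phi(w_1)\phi(w_2)\Omega-|w_1-w_2|^{-4h}\Omega$ would then have a Gram kernel which is smooth across $w_1=w_2$, so they would extend smoothly there. Their scalar product with a vector $T(\vartheta z)\Omega$ is, by (\ref{eqn-BPZ}),
\[
\ank{T(z)\phi(w_1)\phi(w_2)}=\frac{h\,(w_1-w_2)^2\,|w_1-w_2|^{-4h}}{(z-w_1)^2(z-w_2)^2}.
\]
This is not smooth at $w_1=w_2$ when $h>0$. So the limit is not Gaussian.
\end{proof}

\begin{proof}[Proof of theorem \ref{thrm-phi4}]
We use proposition \ref{prop-phi4}. For $\sigma\in(\sigma_c,\sigma_c+1]$ the function $G_\sigma$ is integrable, so $G_\sigma(\infty)=0$. These states form a bounded family. By theorem \ref{thrm-decay}, $G_\sigma(r)\le Kr^{-\kappa}$ uniformly in $\sigma$. Letting $\sigma\downarrow\sigma_c$ gives the same bound at $\sigma_c$. Hence $\mu_{\sigma_c}$ is pure. It satisfies (\ref{eqn-gauss}) and $\int G=\infty$, so theorem \ref{thrm-general} applies.
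\end{proof}

\appendix
\section{Some Recollections}

\subsection{Representations of the Virasoro Algebra}

Let $L(c,h)$ be the irreducible module of highest weight $h$ and central charge $c$. The universal Virasoro vertex algebra is the vacuum module, generated by a vector killed by $L_n$ for $n\ge-1$. Its maximal ideal is the radical of its invariant hermitian form, and the quotient is $L(c,0)$. Its weak modules are the Virasoro modules of central charge $c$ in which each vector is killed by $L_n$ for large $n$.

\begin{prop}\label{prop-rep}
\begin{enumerate}[(i)]
\item \textup{(\cite{FQS,Langlands})} If $0\le c<1$ and the invariant hermitian form on the vacuum module is positive semidefinite, then $c=c_k$ for an integer $k\ge2$.
\item \textup{(\cite{Wang,DLM})} Every weak $L(c_k,0)$-module is a direct sum of modules $L(c_k,h)$ with $h\in\Kac_k$.
\end{enumerate}
\end{prop}

For $k=2$ statement (ii) is trivial, since $L(0,0)=\mb C$.

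\subsection{The Critical Point of $\phi^4_2$}

\begin{prop}\label{prop-phi4}
Let $\mu_\sigma$ be as in theorem \ref{thrm-phi4}, and $\chi(\sigma)=\int G_\sigma(|z|)\,\dd^2z\in(0,\infty]$.
\begin{enumerate}[(i)]
\item \textup{(\cite{GJ}, chapters 11, 12)} The $\mu_\sigma$ are even vacuum states, and form a bounded family when $\sigma$ is bounded. As $\sigma\downarrow\sigma_0$, $G_\sigma$ increases to $G_{\sigma_0}$.
\item \textup{(\cite{Newman,SG})} The inequality (\ref{eqn-gauss}) holds with $K_n=1$.
\item \textup{(\cite{Simon})} If $G_\sigma(r)\to0$ as $r\to\infty$, then $\mu_\sigma$ is pure.
\item \textup{(\cite{GJ74,GJS,MR})} The critical point $\sigma_c$ is finite, and $\chi(\sigma_c)=\infty$.
\end{enumerate}
\end{prop}

The continuity in (i) holds because the two point function in a finite volume $\Lambda$ increases with $\Lambda$ and decreases with $\sigma$, so that the two limits commute. For the last assertion of (iv), recall that Lebowitz's inequality gives $-\partial_\sigma G_\Lambda\le2\,G_\Lambda*G_\Lambda$. With $\chi_\Lambda=\sup_x\int G_\Lambda(x,y)\dd y$, the functions $1/\chi_\Lambda$ are therefore $2$-Lipschitz. So is their limit $1/\chi$, which vanishes for $\sigma<\sigma_c$.

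\subsection{Ultraproducts}\label{app-ultra}

Let $\mathcal H_j$ be Hilbert spaces with commuting operators $H_\pm\ge0$, and fix a free ultrafilter. Bounded sequences $(\psi_j)$ form a Hilbert space under the limiting scalar product, after division by null sequences. We call \textsf{ultraproduct} the closed subspace generated by the sequences of uniformly bounded energy. For $a,b>0$, $D(a,b)$ maps every bounded sequence into this subspace. On it, the $D(a,b)$ form a strongly continuous semigroup, whose generators we again call $H_\pm$.

A sequence of forms with $\nrm{A_j}_{a,b}$ bounded in $j$, for each $a,b>0$, defines a form on the ultraproduct which obeys the limiting bounds. Identities between products of such forms, separated and flanked by factors $D$ with arguments of positive real part, are identities between uniformly bounded operators. They therefore pass to the ultraproduct. Locally uniformly bounded holomorphic functions converge locally uniformly along the ultrafilter, so the integrals used in section \ref{sec-ray} pass to the limit as well.

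\end{document}
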